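\documentclass{article}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[toc,page]{appendix}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\B}{\mathbb{B}}

\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title{On the probability that a random real plane curve is maximal}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
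We determine the rate of rarefaction of maximal real plane curves. A Kostlan random curve of degree $d$ has the largest number of components allowed by Harnack's bound with probability between $e^{-Cd^4}$ and $e^{-cd^4}$. We also show that every maximal curve loses its maximality under some perturbation of relative size $e^{-cd^2}$, and that an integer equation for it must have a coefficient of size at least $e^{cd^2}$; both orders are optimal. The proof combines a Poincar\'e inequality on complex plane curves with a Kac-Rice type estimate for a large number of critical points, applied only to configurations whose covariance matrix is quantitatively nondegenerate.
\end{abstract}

\begin{itemize}
\item \textbf{Keywords and Phrases:} Maximal Curves, Kostlan Polynomials, Critical Points, Kac-Rice Formula, Poincar\'e Inequality
\item \textbf{AMS Classification:} 14P25, 60G60, 60D05, 60F10, 30F10
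\end{itemize}

\section{Introduction}

\subsection{Statement of the main results}

Gayet and Welschinger \cite{GW} discovered that real algebraic curves with the maximal number of components are exponentially rare. Their theorem is an upper bound, and leaves open the true rate of decay. In this paper we find that rate for curves in the projective plane. We begin by fixing the model.

Let
\[
F(x,y,z)=\sum_{i+j\le d}a_{ij}\,x^iy^jz^{d-i-j}
\]
be a real form of degree $d$. We call $F$ nonsingular if the complex curve $\{F=0\}\subset\C P^2$ is nonsingular; this curve then has genus $g=(d-1)(d-2)/2$. Write $b_0(F)$ for the number of connected components of $\{F=0\}\subset\R P^2$. By Harnack's theorem \cite{Harnack}, a nonsingular form satisfies
\[
b_0(F)\le g+1,
\]
and $F$ is called \emph{maximal} if it is nonsingular and equality holds.

In the Kostlan ensemble the $a_{ij}$ are independent centred Gaussian variables with variances $d!/(i!\,j!\,(d-i-j)!)$. More generally, we allow $(a_{ij})$ to be any centred Gaussian vector whose covariance matrix $\Sigma_d$ satisfies
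\begin{equation}\label{eq:cov}
e^{-Kd}\,\mathrm{Id}\le\Sigma_d\le e^{Kd}\,\mathrm{Id}
\end{equation}
for some fixed $K\ge0$. This includes independent standard coefficients, and the measures induced by all the Hermitian metrics on $\mathcal O(1)$ considered in \cite{GW}. Almost surely $F$ is nonsingular. Our main result is the following.

\begin{theorem}\label{th:main}
There are constants $c,C>0$, depending only on $K$, such that for all sufficiently large $d$
\begin{equation}\label{eq:main}
e^{-Cd^4}\le\Prob\{F\text{ is maximal}\}\le e^{-cd^4}.
\end{equation}
Moreover, for every integer $r\ge0$ with $r+1\le cd/\log d$,
\begin{equation}\label{eq:mainr}
\Prob\{b_0(F)\ge g+1-r\}\le\exp\Big(-\frac{c\,d^4}{r+1}\Big).
\end{equation}
\end{theorem}

\begin{remark}
For fixed $r$ the order $d^4$ in \eqref{eq:mainr} is optimal, by \eqref{eq:main}. We do not know whether the dependence on $r$ is optimal when $r\to\infty$. We also do not treat surfaces other than the plane.
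\end{remark}

The method has two consequences that hold for every maximal curve. Below, $\|\cdot\|$ and $\|\cdot\|_1$ denote the $\ell^2$ and $\ell^1$ norms of the coefficient vector of a polynomial.

\begin{corollary}\label{cor:det}
There is an absolute constant $c>0$ such that the following holds for every maximal form $F$ of sufficiently large degree $d$.
\begin{enumerate}
\item[(i)] There is a real nonsingular form $F'$ of degree $d$ which is not maximal and satisfies $\|F'-F\|\le e^{-cd^2}\|F\|$.
\item[(ii)] If $F$ has integer coefficients, then $\max|a_{ij}|\ge e^{cd^2}$.
\end{enumerate}
Both statements are optimal up to the value of $c$.
\end{corollary}

\subsection{On the exponent four}

One might have expected the exponent three. For complex Gaussian forms, a macroscopic deviation of the zero set, such as missing a fixed ball, has probability $e^{-\Theta(d^3)}$ \cite{SZZ}. The same price buys a positive proportion of Harnack's bound. Indeed, let $\mathcal T_k$ be the Chebyshev polynomial of degree $k=\lfloor d/2\rfloor$. The polynomial $\mathcal T_k(x)^2+\mathcal T_k(y)^2-1/2$ has coefficients $e^{O(d)}$, and it keeps at least $k^2$ components under every perturbation of $\ell^1$ norm less than $1/2$. Hence $\Prob\{b_0(F)\ge k^2\}\ge e^{-Cd^3}$, where $k^2\sim g/2$.

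Theorem \ref{th:main} shows that maximality is a constraint of a different order. As we shall see, it forces about $d^2$ critical points to be degenerate up to an error $e^{-cd^2}$, and each of these near-degeneracies has to be paid for.

\subsection{Overview of the proof}

The lower bound comes from an explicit open set of Harnack curves. For the upper bound we study the $d(d-1)$ critical points of the coordinate $x$ on the complex curve, in suitable affine coordinates.

The first step is deterministic. We prove a Poincar\'e inequality on an arbitrary nonsingular plane curve: if most critical points are nondegenerate at precision $e^{-T}$, then a function which varies substantially along the fibres of $x$ has Dirichlet energy at least $cd^2/T$. On the other hand, the quotient of a maximal curve by complex conjugation is a planar surface, so the argument of Hersch \cite{Hersch} produces such a function with bounded energy. A maximal curve therefore has $cd^2$ critical points which are degenerate at precision $e^{-cd^2}$.

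The second step bounds the probability of this event. A Kac-Rice computation suggests that $k$ such points cost $e^{-ckd^2}$. However, the points may cluster, and then the covariance matrix of the corresponding jets is nearly singular. Here we follow the idea of the approximate Kac-Rice formula of Cammarota, Marinucci and Wigman \cite{CMW}, who credit its inspiration to Rudnick and Wigman. The Gaussian computation is made only on configurations where nondegeneracy can be verified, and the other configurations are controlled by a separate argument. In \cite{CMW} this is done for pairs of critical points of spherical harmonics, and the criterion is their distance. We need about $d^2$ points at once, and distance is no longer a sufficient criterion. We replace it by a triangularity condition, and show by a determinant inequality that a fixed proportion of the points always satisfies it. On these configurations it is enough to use a Riemann sum in place of the Kac-Rice integral.

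\subsection{Background and motivation}

\subsubsection{Rarefaction of maximal curves}

A typical Kostlan curve has a number of components of order $d$, far below Harnack's bound \cite{GW2,NS}. Gayet and Welschinger \cite{GW} proved, on any real projective surface, that the curves within $O(d)$ components of maximality have probability at most $e^{-cd}$. They too exploit the fact that such a curve, cut along its real part, has small genus; they do so through the theory of laminar currents.

Diatta and Lerario \cite{DL} obtained the bound $e^{-cd}$ for Kostlan hypersurfaces of $\R P^n$ with total Betti number at least $\alpha d^n$, by approximation with polynomials of lower degree. Ancona \cite{Ancona} proved rarefaction of maximal hypersurfaces in arbitrary real projective manifolds, with the bound $e^{-cd}$ for analytic metrics. Bayraktar and Karaca \cite{BK} improved the rate for curves, also for sub-Gaussian coefficients, by means of the Hanson-Wright inequality, which operates at the speed $d^2$ given by the dimension of the space of sections. These works concern wider classes of varieties and of events than ours. For maximal plane curves we know of no earlier upper bound that matches a lower bound.

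\subsubsection{Constructions of maximal curves}

The first part of Hilbert's sixteenth problem asks for the possible arrangements of the components of a maximal curve. The constructions of Harnack and Hilbert, and Viro's patchworking \cite{IV}, all proceed by very small perturbations of degenerate curves. It is natural to ask how far from the discriminant a curve with extremal topology can lie; see Raffalli \cite{Raffalli}. Corollary \ref{cor:det} shows that small parameters cannot be avoided, and that patchworking already attains the best possible order.

\subsection{Plan of the paper}

Section \ref{sec:lower} proves the lower bound. Section \ref{sec:crit} states the two principal estimates on critical points and deduces the upper bound from them. These estimates are proved in sections \ref{sec:poincare} and \ref{sec:KR}, and section \ref{sec:cor} contains the proof of Corollary \ref{cor:det}. Two elementary lemmas, on the choice of coordinates and on the local shape of the curve, are proved in the appendix.

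Throughout, $d$ is sufficiently large. The positive constants $c,C$ may change from line to line and depend at most on $K$. We write $N_d=(d+1)(d+2)/2$ for the number of coefficients, $\B=\{|x|\le1,\ |y|\le1\}\subset\C^2$ for the closed bidisc, and $|\cdot|$ for the maximum norm on $\C^2$ and $\C^3$.

\section{The lower bound}\label{sec:lower}

The following lemma is the patchworking construction of Harnack curves \cite{IV}. We include the proof because we need the parameter $b$ to be independent of $d$. Put $Q(\alpha)=\alpha_1^2+\alpha_1\alpha_2+\alpha_2^2$.

\begin{lemma}\label{lem:harnack}
There is an absolute integer $b\ge2$ such that every nonsingular form with coefficients
\begin{equation}\label{eq:box}
a_\alpha=(-1)^{\alpha_1\alpha_2}\,\theta_\alpha\,b^{-Q(\alpha)},\qquad\theta_\alpha\in[1,2],
\end{equation}
is maximal.
\end{lemma}

\begin{proof}
Parametrize the quadrant with signs $s\in\{\pm1\}^2$ by $x=s_1b^{2u_1+u_2}$, $y=s_2b^{u_1+2u_2}$, $u\in\R^2$. Then
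\begin{equation}\label{eq:theta}
F(x,y,1)=b^{Q(u)}\sum_\alpha(-1)^{\alpha_1\alpha_2}s_1^{\alpha_1}s_2^{\alpha_2}\,\theta_\alpha\,b^{-Q(\alpha-u)}.
\end{equation}
The sign of a term depends only on $\alpha$ modulo $2$. In each quadrant one parity class, which we call exceptional, has the sign opposite to the other three. Each class is exceptional in exactly one quadrant.

In the metric $Q$, the lattice $\Z^2$ is the vertex set of the tiling by equilateral triangles of side one. The three vertices of a triangle lie in different parity classes. If $u$ is on an edge, then $Q(\alpha-u)\le1/4$ for one endpoint, and $Q(\alpha-u)\ge3/4$ for all lattice points other than the two endpoints. The latter points contribute at most
\[
2b^{-1/2}\sum_{\alpha\in\Z^2}2^{-Q(\alpha-u)/3}\le Cb^{-1/2}
\]
to the sum in \eqref{eq:theta}. Hence, for large $b$, if the terms of both endpoints occur and have the same sign, then $F$ has this sign along the whole edge. In the same way, at $u=\alpha$ the sign of $F$ is that of the term $\alpha$.

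Let $\alpha$ be one of the $g$ interior lattice points of the Newton triangle, and take the quadrant in which its class is exceptional. The six triangles at $\alpha$ form a hexagon. The form $F$ has one sign at the centre and the opposite sign on the whole boundary, so the interior of the hexagon contains a component of the real curve. Hexagons centred at different points of the same class have disjoint interiors. This gives $g$ components, none of which meets a coordinate axis.

Finally, $F(0,0,1)>0$, whereas $F(-b^2,0,1)=b\sum_i(-1)^i\theta_{(i,0)}b^{-(i-1)^2}<0$ for large $b$. Thus one more component meets the axis $y=0$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{th:main}]
Multiply the box \eqref{eq:box} by $e^{-Kd}$. Since $Q(\alpha)\le d^2$, the resulting box has volume at least $(e^{-Kd}b^{-d^2})^{N_d}\ge e^{-Cd^4}$. By \eqref{eq:cov}, the Gaussian density on it is at least $e^{-Cd^3}$.
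\end{proof}

\section{Nearly degenerate critical points}\label{sec:crit}

\subsection{Admissible coordinates}

\begin{definition}
A polynomial
\[
P(x,y)=y^d+\sum_{i+j\le d,\ j<d}c_{ij}\,x^iy^j,\qquad\sum|c_{ij}|\le1,
\]
is \emph{admissible} if its projective curve $\cC$ is nonsingular, and all the critical points of the map $\pi=x:\cC\to\C P^1$ are simple and satisfy $|x|\le1$.
\end{definition}

The map $\pi$ has degree $d$. By the bound on the coefficients, every affine point of $\cC$ satisfies
\begin{equation}\label{eq:ybound}
|y|\le\max(1,|x|).
\end{equation}
The critical points are the solutions of $P=P_y=0$. There are $d(d-1)$ of them, and they lie in $\B$. At each of them the Jacobian of $(P,P_y)$ equals
\[
J=P_xP_{yy}\ne0.
\]
We call a critical point \emph{$T$-degenerate} if $|J|<e^{-T}$, and \emph{$T$-regular} otherwise. Let $\cN_T(P)$ be the number of $T$-degenerate critical points.

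\begin{lemma}\label{lem:coord}
There is a set $\mathcal A_d$ of at most $d^{10}$ invertible $3\times3$ matrices, with integer entries bounded by $d^8$, with the following property. For every nonsingular form $F$ of degree $d$ there is $A\in\mathcal A_d$ such that $(F\circ A)(x,y,1)$ is a nonzero multiple of an admissible polynomial.
\end{lemma}

The proof is in Appendix \ref{app:coord}. Note that $b_0(F\circ A)=b_0(F)$, and that the linear map $F\mapsto F\circ A$ and its inverse have norm at most $d^{Cd}$.

\subsection{Statement of the principal estimates}

\begin{proposition}\label{prop:geo}
There is an absolute constant $c_1>0$ such that the following holds. Let $P$ be a real admissible polynomial whose real projective curve has at least $g+1-r$ components, where $1\le r+1\le c_1d$. Then
\[
\cN_T(P)\ge c_1d^2\qquad\text{for}\quad T=\frac{c_1d^2}{r+1}.
\]
\end{proposition}

\begin{proposition}\label{prop:prob}
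Let $t_0\ge d$ and $T=1000\,t_0$. Let $R(x,y)$ be a real centred Gaussian polynomial of degree at most $d$, whose $N_d$ coefficients have covariance matrix at least $e^{-2t_0}\mathrm{Id}$. Then the event
\[
\big\{\|R\|_1\le e^{t_0},\text{ and $R$ is a nonzero multiple of an admissible $P$ with }\cN_T(P)\ge c_1d^2\big\}
\]
has probability at most $e^{-cd^2T}$.
\end{proposition}

\subsection{Proof of Theorem \ref{th:main}}

\begin{proof}[Proof of the upper bounds assuming Propositions \ref{prop:geo} and \ref{prop:prob}]
It suffices to prove \eqref{eq:mainr}. Put $T=c_1d^2/(r+1)$ and $t_0=T/1000$. By \eqref{eq:cov} and the Gaussian tail bound, $\Prob\{\|F\|>d^d\}\le e^{-d^5}$.

For $A\in\mathcal A_d$ let $R_A=(F\circ A)(x,y,1)$. The covariance matrix of its coefficients is at least $d^{-Cd}\mathrm{Id}$, and $\|R_A\|_1\le d^{Cd}$ whenever $\|F\|\le d^d$. If the constant in the condition $r+1\le cd/\log d$ is small enough, then $d^{Cd}\le e^{t_0}$.

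Suppose that $F$ is nonsingular, $\|F\|\le d^d$ and $b_0(F)\ge g+1-r$. By Lemma \ref{lem:coord} and Proposition \ref{prop:geo}, the event of Proposition \ref{prop:prob} occurs for some $R_A$. Therefore
\[
\Prob\{b_0(F)\ge g+1-r\}\le e^{-d^5}+d^{10}e^{-cd^2T},
\]
which gives \eqref{eq:mainr}.
\end{proof}

\section{A Poincar\'e inequality on plane curves}\label{sec:poincare}

In this section we prove Proposition \ref{prop:geo}. Fix an admissible $P$. Let $\omega$ be the rotation invariant probability measure on $\C P^1$, and let $\mu=\pi^*\omega/d$, a probability measure on $\cC$. For a real function $\chi$ on $\cC$ define its fibre mean, fibre variance and energy by
\[
\bar\chi(x)=\frac1d\sum_{\pi(p)=x}\chi(p),\qquad
\cV(\chi)=\int_\cC(\chi-\bar\chi\circ\pi)^2\,d\mu,\qquad
\cE(\chi)=\int_\cC|\nabla\chi|^2\,dA.
\]
The energy depends only on the conformal structure. In a holomorphic coordinate we write $\cL f=(2\pi)^{-1}\Delta f\,dA$, understood as a distribution; this is also conformally invariant. Thus $\cL\log|x|=\delta_0$ and $\cL\log\sqrt{1+|x|^2}=\omega$ on $\C$.

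\subsection{Statement of the inequality}

\begin{proposition}\label{prop:poincare}
For every $T\ge d$ and every Lipschitz function $\chi:\cC\to[-1,1]$,
\begin{equation}\label{eq:poincare}
\cV(\chi)\le\frac1{100}+\frac{C}{d^2}\big(T\,\cE(\chi)+\cN_T(P)\big),
\end{equation}
where $C$ is an absolute constant.
\end{proposition}

The real structure plays no role in \eqref{eq:poincare}. It enters only through the choice of test functions.

\begin{lemma}\label{lem:hersch}
Suppose that $P$ is real and its real projective curve has $g+1-r$ components, with $0\le r\le g$. Then there are Lipschitz functions $\chi_1,\chi_2,\chi_3$ on $\cC$ such that
\[
\sum_i\chi_i^2=1,\qquad\int\chi_i\,d\mu=0,\qquad\sum_i\cE(\chi_i)\le32\pi(r+1).
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:geo} assuming Proposition \ref{prop:poincare} and Lemma \ref{lem:hersch}]
Take the functions of Lemma \ref{lem:hersch}; their total energy is at most $32\pi(r+1)$. By the Cauchy-Schwarz inequality, $\bar\chi_i$ has energy at most $\cE(\chi_i)/d$ on $\C P^1$. It has mean zero, so the Poincar\'e inequality on the round sphere gives $\int\bar\chi_i^2\,d\omega\le\cE(\chi_i)/(8\pi d)$. Hence, if $c_1\le1/8$,
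\[
\sum_i\cV(\chi_i)=1-\sum_i\int\bar\chi_i^2\,d\omega\ge1-\frac{4(r+1)}d\ge\frac12.
\]
Since $T=c_1d^2/(r+1)\ge d$, we may sum \eqref{eq:poincare} over $i$ to obtain
\[
\frac12\le\frac3{100}+32\pi Cc_1+\frac{3C\,\cN_T(P)}{d^2}.
\]
For $c_1$ small enough this implies $\cN_T(P)\ge c_1d^2$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:hersch}}

The argument is that of Hersch \cite{Hersch} for $r=0$. Its extension to higher genus is due to Yang and Yau \cite{YY}, and to Li and Yau \cite{LY} and Karpukhin \cite{Karpukhin} for non-orientable surfaces.

Give $\cC$ a smooth conformal metric invariant under complex conjugation. The quotient by conjugation is a compact connected surface with Euler characteristic $1-g$ and with $g+1-r$ boundary circles. Glue a disc to each circle and extend the metric smoothly. We obtain a closed surface $X$ with Euler characteristic $2-r$, and a Lipschitz map $\cC\to X$ which is at most two-to-one and is a local isometry off the real locus.

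If $X$ is orientable, it is a Riemann surface of genus $r/2$. By the Riemann-Roch theorem it has a nonconstant holomorphic map to the sphere of degree at most $r/2+1$.

Otherwise its orientation cover has genus $r-1$ and carries an antiholomorphic involution $\tau$ without fixed points. On this cover take a meromorphic function $f_0$ with a single pole, of order at most $r$. Then $f=f_0+\overline{f_0\circ\tau}$ is nonconstant, has degree at most $2r$, and satisfies $f\circ\tau=\bar f$. So $\operatorname{Re}f+i|\operatorname{Im}f|$ descends to a map from $X$ to the sphere which is at most $2r$-to-one.

In both cases we get a Lipschitz map $\Phi:\cC\to S^2\subset\R^3$ which is conformal or anticonformal almost everywhere, and whose fibres have at most $4(r+1)$ points. The measure $\Phi_*\mu$ has no atoms. By Hersch's lemma, every such measure can be moved by a M\"obius transformation to one with barycentre $0$. Compose $\Phi$ with this transformation, and let $\chi_i$ be the three coordinates of the resulting map. By conformality, $\sum_i\cE(\chi_i)$ is twice the area of the image counted with multiplicity. It is therefore at most $2\cdot4\pi\cdot4(r+1)$. \qed

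\subsection{Proof of Proposition \ref{prop:poincare}}

We abbreviate $\cN=\cN_T(P)$, and omit $T$ from the words regular and degenerate. Let $\Omega\subset\C P^1$ be the complement of the set of critical values of $\pi$.

\subsubsection{The interaction between sheets}

For distinct points $p,q$ above $x\in\Omega$ put
\[
G(p,q)=\log\frac{2\sqrt{1+|x|^2}}{|y(p)-y(q)|}.
\]
By \eqref{eq:ybound} we have $G\ge0$. Along any two local sheets, $G$ is a smooth function of $x$ with $\cL G=\omega$. This includes $x=\infty$, where the $d$ values of $y/x$ are distinct. Since $P$ is monic in $y$,
\[
U(p):=\sum_{q\ne p}G(p,q)=(d-1)\log\big(2\sqrt{1+|x|^2}\big)-\log|P_y(p)|.
\]
The function $P_y$ has a simple zero on $\cC$ at each critical point. Therefore, on $\cC$,
\begin{equation}\label{eq:LU}
\cL U=d(d-1)\mu-\sum_{a\text{ critical}}\delta_a.
\end{equation}

We next remove the poles at the regular points. The following lemma is proved in Appendix \ref{app:local}.

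\begin{lemma}\label{lem:local}
Let $\rho=e^{-9T}$. For a regular critical point $a=(x_a,y_a)$, let $D_a$ be the component of $\pi^{-1}\{|x-x_a|<\rho\}$ containing $a$. Then $D_a$ is a disc with a holomorphic coordinate $w$, $|w|<\sqrt\rho$, such that $w^2=x-x_a$. On its closure,
\[
|P_y|\ge e^{-T}|w|,\qquad|y(w)-y(-w)|\le2|w|/\sqrt\rho.
\]
The discs $D_a$ are pairwise disjoint.
\end{lemma}

If $p,q$ are the two points $\pm w$ of some $D_a$, set
\[
\widetilde G(p,q)=G(p,q)-\log\frac{\sqrt\rho}{|w|}.
\]
For all other pairs set $\widetilde G=G$. Lemma \ref{lem:local} shows that $\widetilde G\ge0$. Over $\Omega$ the function $\widetilde G$ is locally Lipschitz, and $\cL\widetilde G=\omega$, except that for the pair of sheets meeting at a regular point $a$
\begin{equation}\label{eq:LG}
\cL\widetilde G=\omega-\tfrac12\sigma_a.
\end{equation}
Here $\sigma_a$ is the uniform probability measure on the circle $|x-x_a|=\rho$.

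Let $\widetilde U(p)=\sum_{q\ne p}\widetilde G(p,q)$. Outside the discs $D_a$ it equals $U$. On the closure of $D_a$, Lemma \ref{lem:local} gives
\[
\widetilde U\le2d+T-\tfrac12\log\rho<8T.
\]
Consequently the function
\[
h=\max(\widetilde U-8T,\,0)
\]
vanishes near these closed discs. By \eqref{eq:LU} it is subharmonic away from the degenerate points, and $\cL h=\nu-\sum_{a\text{ degenerate}}\delta_a$ with $\nu\ge0$. The total mass of $\cL h$ is zero, and $\nu=d(d-1)\mu$ on the open set $\{h>0\}$. Hence
\begin{equation}\label{eq:nu}
\nu(\cC)=\cN,\qquad\mu\{h>0\}\le\frac{\cN}{d(d-1)}.
\end{equation}

\subsubsection{A corrected test function}

Integrating $\sum(\chi(p)-\chi(q))^2\cL\widetilde G(p,q)$ by parts would produce terms containing $\nabla\widetilde G$, which are difficult to estimate. We avoid them by first solving a linear system in each fibre.

Let $\beta=10^{-3}/T$. For $x\in\Omega$ define a symmetric operator $M=M(x)$ on the real functions on $\pi^{-1}(x)$ by
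\[
(M\xi)_p=(1+2\beta h(p))\,\xi_p-\beta\sum_{q\ne p}\widetilde G(p,q)(\xi_p-\xi_q).
\]
Its quadratic form is
\[
\langle M\xi,\xi\rangle=\sum_p(1+2\beta h(p))\,\xi_p^2-\beta\sum_{\{p,q\}}\widetilde G(p,q)(\xi_p-\xi_q)^2,
\]
where the last sum runs over unordered pairs and is at most $2\sum_p\widetilde U(p)\xi_p^2$. Now
\[
1+2\beta h-2\beta\widetilde U\ge1-16\beta T\ge\tfrac12,
\]
so $M\ge\frac12\mathrm{Id}$. The same inequality, used at a point where $|\xi_p|$ is largest, gives $\max_p|(M\xi)_p|\ge\frac12\max_p|\xi_p|$.

From now on $\xi$ denotes the function on $\pi^{-1}(\Omega)$ defined in each fibre by
\[
M\xi=\chi.
\]
It is locally Lipschitz, and $|\xi|\le2$. Where $h=0$ we have $|\chi-\xi|\le4\beta\widetilde U\le0.032$, and everywhere $|\chi-\xi|\le3$. By \eqref{eq:nu},
\begin{equation}\label{eq:compare}
\cV(\chi)\le2\cV(\xi)+2\int(\chi-\xi)^2d\mu\le2\cV(\xi)+\frac1{100}+\frac{18\,\cN}{d(d-1)}.
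\end{equation}

\subsubsection{Integration by parts}

Label the sheets locally over $\Omega$, so that $M$ is a matrix-valued function and $\chi,\xi$ are vector-valued functions. The vector field
\[
W=\langle(\nabla M)\xi,\xi\rangle
\]
does not depend on the labelling. The entries of $\Delta M$ are measures and $\xi$ is locally Lipschitz, so that
\[
\operatorname{div}W=\langle(\Delta M)\xi,\xi\rangle+2\langle(\nabla M)\xi,\nabla\xi\rangle
\]
in the sense of distributions. Differentiating $M\xi=\chi$ gives $(\nabla M)\xi=\nabla\chi-M\nabla\xi$. Thus, for every smooth function $\varphi$ with compact support in $\Omega$,
\begin{equation}\label{eq:ibp}
-\int\varphi\,\langle(\cL M)\xi,\xi\rangle+\frac1\pi\int\varphi\,\big(\langle M\nabla\xi,\nabla\xi\rangle-\langle\nabla\chi,\nabla\xi\rangle\big)\,dA=\frac1{2\pi}\int W\cdot\nabla\varphi\,dA.
\end{equation}
Take $\varphi=\varphi_\eta$ equal to $0$ within distance $\eta$ of the critical values, equal to $1$ beyond distance $2\eta$, and radially increasing in between. We examine the three terms as $\eta\to0$.

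For the first term, note that $\sum_{\{p,q\}}(\xi_p-\xi_q)^2=d\sum_p(\xi_p-\bar\xi)^2$. By \eqref{eq:LG}, \eqref{eq:nu} and $|\xi|\le2$, the limit of the first term is at least
\[
\beta d^2\cV(\xi)-\frac\beta2\sum_{a\text{ regular}}I_a-8\beta\cN,
\qquad\text{where}\quad I_a=\int\big(\xi(w)-\xi(-w)\big)^2d\sigma_a.
\]

For the second term, $M\ge\frac12\mathrm{Id}$ implies
\[
\langle M\nabla\xi,\nabla\xi\rangle-\langle\nabla\chi,\nabla\xi\rangle\ge\sum_p\Big(\frac14|\nabla\xi_p|^2-|\nabla\chi_p|^2\Big).
\]

For the right-hand side, let $x$ tend to a critical value $x_0$. For each degenerate point above $x_0$, with sheets $p,q$, each of the three functions $h(p)$, $h(q)$ and $\widetilde G(p,q)$ equals $-\frac12\log|x-x_0|$ plus a Lipschitz function of $\sqrt{x-x_0}$. All other values of $h$ and $\widetilde G$ are Lipschitz functions of $\sqrt{x-x_0}$. So, if there are $n_0$ degenerate points above $x_0$,
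\[
|W|\le n_0\,\frac{2\cdot2\beta\cdot4+16\beta}{2|x-x_0|}+O\big(|x-x_0|^{-1/2}\big)=\frac{16\beta n_0}{|x-x_0|}+O\big(|x-x_0|^{-1/2}\big).
\]
The implied constant may depend on $P$ and $T$, which are fixed. Hence the right-hand side of \eqref{eq:ibp} is at most $16\beta\cN+o(1)$.

Combining these bounds and using Fatou's lemma, we obtain
\begin{equation}\label{eq:energy}
\beta d^2\cV(\xi)+\frac{\cE(\xi)}{4\pi}\le\frac{\cE(\chi)}\pi+24\beta\cN+\frac\beta2\sum_{a\text{ regular}}I_a.
\end{equation}

\subsubsection{The contribution of the regular points}

By \eqref{eq:energy}, $\cE(\xi)$ is finite. Since $\xi$ is bounded and points have zero capacity, $\xi\in W^{1,2}(\cC)$. Let $\hat\xi_n$ be the Fourier coefficients of $\xi$ on $\partial D_a$, as a function of $\arg w$. By the Dirichlet principle,
\[
I_a=4\sum_{n\text{ odd}}|\hat\xi_n|^2\le4\sum_n|n|\,|\hat\xi_n|^2\le\frac2\pi\int_{D_a}|\nabla\xi|^2\,dA.
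\]
The discs are disjoint and $\beta\le1/4$, so the last term of \eqref{eq:energy} is at most $\cE(\xi)/(4\pi)$. Therefore
\[
d^2\cV(\xi)\le\frac{10^3\,T}{\pi}\,\cE(\chi)+24\,\cN.
\]
Together with \eqref{eq:compare}, this proves \eqref{eq:poincare}. \qed

\section{Approximate Kac-Rice for many critical points}\label{sec:KR}

In this section we prove Proposition \ref{prop:prob}.

\subsection{Selection of a nondegenerate configuration}

Let $V_D$ be the space of complex polynomials of degree less than $D$ in each of the variables $x,y$, and fix $D=\lfloor d/8\rfloor$. Note that $\|u\|_1\le D\|u\|$ for $u\in V_D$.

\begin{definition}
A sequence $z_1,\dots,z_k\in\B$ is \emph{$t$-free} if there are polynomials $u_1,\dots,u_k\in V_D$ with real coefficients such that
\[
\|u_i\|\le1,\qquad|u_i(z_i)|\ge e^{-t},\qquad u_i(z_j)=0\quad\text{for }j<i.
\]
\end{definition}

The next lemma says that if polynomials distinguish a set of points at a fine precision, then they distinguish a fixed proportion of them at a much coarser precision. The multiplication of extremal monic polynomials in its proof is borrowed from Zakharyuta's work on the transfinite diameter \cite{Zakharyuta}.

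\begin{lemma}\label{lem:select}
Fix an integer $m\ge20$, and let $d$ be large in terms of $m$. Let $t\ge d$, and let $S\subset\B$ consist of $n\le d^2$ points, with $nt\ge d^{5/2}$. Suppose that for every $p\in S$ there is a polynomial $L_p$ of degree at most $2d$ with
\[
L_p(p)=1,\qquad L_p=0\text{ on }S\setminus\{p\},\qquad\|L_p\|\le e^{(m-2)t}.
\]
For each $p\in S$ let $p^*\in\B$ satisfy $|p-p^*|\le e^{-2t}$. Then the set $\{p^*:p\in S\}$ contains a $t$-free sequence of length at least $n/(4m^3)$.
\end{lemma}

\begin{proof}
Consider the Hermitian forms
\[
H_s(u)=\|u\|^2+e^{2s}\sum_{p\in S}|u(p)|^2.
\]
Let $\Delta_1$ be the determinant of $H_t$ on $V_D$, and $\Delta_m$ the determinant of $H_{mt}$ on $V_{mD}$, both in the monomial basis. We first claim that
\begin{equation}\label{eq:doubling}
\log\Delta_m\le m^3\big(\log\Delta_1+2D^2\log D\big).
\end{equation}
Order the monomials lexicographically. The Gram-Schmidt process for $H_t$ gives monic polynomials $v_\alpha\in V_D$ with leading exponents $\alpha\in\{0,\dots,D-1\}^2$, such that $\Delta_1=\prod_\alpha H_t(v_\alpha)$. For $0\le i,j<m$ the polynomial $x^iy^jv_\alpha^m\in V_{mD}$ is monic with leading exponent $m\alpha+(i,j)$. These polynomials thus form a unitriangular basis of $V_{mD}$. Since $S\subset\B$ and $\|v_\alpha^m\|\le\|v_\alpha\|_1^m$,
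\[
H_{mt}(x^iy^jv_\alpha^m)\le D^{2m}H_t(v_\alpha)^m.
\]
Hadamard's inequality now gives \eqref{eq:doubling}.

Next we bound $\Delta_m$ from below. The polynomials $L_p$ belong to $V_{mD}$, and $u=\sum\lambda_pL_p$ satisfies
\[
H_{mt}(u)\ge e^{2mt}\sum|\lambda_p|^2\ge\frac{e^{4t}}n\|u\|^2\ge e^{2t}\|u\|^2.
\]
So $n$ eigenvalues of $H_{mt}$ are at least $e^{2t}$, and all the others are at least $1$. Hence $\log\Delta_m\ge2nt$.

Finally, take a $t$-free sequence $z_1,\dots,z_k$ among the points $p^*$ which cannot be prolonged. The real polynomials in $V_D$ vanishing at $z_1,\dots,z_k$ form a real subspace of codimension at most $2k$. Each such $u$ satisfies $|u(p^*)|\le e^{-t}\|u\|$ for all $p\in S$, and hence $|u(p)|\le2e^{-t}\|u\|$. On the complexification of this subspace we therefore have $H_t(u)\le(1+8n)\|u\|^2$. On all of $V_D$ we have $H_t(u)\le(1+nD^2e^{2t})\|u\|^2$. By the minimax principle,
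\[
\log\Delta_1\le4kt+Cd^2\log d.
\]
Substituting in \eqref{eq:doubling} gives $2nt\le m^3(4kt+Cd^2\log d)$. Since $nt\ge d^{5/2}$, the lemma follows.
\end{proof}

\subsection{The Gaussian estimate on free sequences}

Let $R$ be as in Proposition \ref{prop:prob}, and let $t\ge t_0$. The coefficients of $R$ are real, so its jet at a point has fewer degrees of freedom when that point is real. For this reason we use two nets. Put
\[
\delta_1=e^{-30t},\qquad\delta_2=e^{-500t}.
\]
Let $\Xi_1$ be a $(\delta_1/2)$-net of $[-1,1]^2$ with at most $C\delta_1^{-2}$ points. Let $\Xi_2$ be a $\delta_2$-net of $\{z\in\B:|\operatorname{Im}z|\ge\delta_1/2\}$, contained in that set, with at most $C\delta_2^{-4}$ points. For $z\in\Xi_l$ write $\delta(z)=\delta_l$. Every $p\in\B$ is then within distance $\delta(p^*)$ of some $p^*\in\Xi_1\cup\Xi_2$.

For a net point $z$ and an operator $\partial\in\{\partial_x,\partial_y^2\}$, put
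\[
\Lambda_{z,\partial}(R)=\big(R(z),R_y(z),\partial R(z)\big).
\]
This vector lies in $\R^3$ if $z\in\Xi_1$, and in $\C^3=\R^6$ if $z\in\Xi_2$. We say that $z$ is \emph{occupied} if $|\Lambda_{z,\partial}(R)|\le e^{2t}\delta(z)$ for at least one of the two operators.

\begin{lemma}\label{lem:gauss}
For every $k\ge1$, the probability that there is a $t$-free sequence of $k$ occupied net points is at most $e^{-kt}$.
\end{lemma}

\begin{proof}
Fix a $t$-free sequence of net points $z_1,\dots,z_k$, with polynomials $u_i$, and fix an operator for each point. Write $\Lambda_i$ for the corresponding linear maps. Let $E_i$ be the space of real polynomials of degree at most $d$ whose $2$-jets vanish at $z_1,\dots,z_{i-1}$. We claim that every unit vector $v$ in the target of $\Lambda_i$ has a preimage in $E_i$ of norm at most
\begin{equation}\label{eq:lift}
e^{6t}\quad\text{if }z_i\in\Xi_1,\qquad e^{6t}\delta_1^{-5}\quad\text{if }z_i\in\Xi_2.
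\end{equation}

To see this, choose a quadratic polynomial $f$ with bounded coefficients and $\Lambda_i(f)=v$, real if $z_i$ is real. The $2$-jet of $fu_i^{-3}$ at $z_i$ is bounded by $Cd^4e^{5t}$.

If $z_i\in\Xi_1$, let $w$ be the Taylor polynomial of order two of $fu_i^{-3}$ at $z_i$.

If $z_i=(x_i,y_i)\in\Xi_2$, then $|x_i-\bar x_i|\ge\delta_1$ or $|y_i-\bar y_i|\ge\delta_1$; we treat the first case, the second being the same. Let $w_0$ be the Taylor polynomial of order two of $fu_i^{-3}(x-\bar x_i)^{-3}$ at $z_i$, and put
\[
w=(x-\bar x_i)^3w_0+(x-x_i)^3\,\overline{w_0},
\]
where the bar on $w_0$ conjugates its coefficients. The coefficients of $w$ are bounded by $Cd^4e^{5t}\delta_1^{-5}$.

In both cases $w$ is real and has the same $2$-jet at $z_i$ as $fu_i^{-3}$. The polynomial $u_i^3w$ has degree at most $3d/4+5\le d$ and belongs to $E_i$. It is mapped to $v$, and it satisfies \eqref{eq:lift} because $t\ge d$. This proves the claim.

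The polynomial $R$ is a standard Gaussian vector for a Euclidean norm which is at most $e^t\|\cdot\|$. Given its $2$-jets at $z_1,\dots,z_{i-1}$, it is the sum of a fixed polynomial and a standard Gaussian vector in $E_i$. By the claim, the conditional covariance matrix of $\Lambda_i(R)$ is at least $e^{-14t}\mathrm{Id}$ if $z_i\in\Xi_1$, and at least $e^{-14t}\delta_1^{10}\mathrm{Id}$ if $z_i\in\Xi_2$. So the conditional probability that $|\Lambda_i(R)|\le e^{2t}\delta(z_i)$ is at most $\kappa(z_i)$, where
\[
\kappa=C(e^{9t}\delta_1)^3\ \text{ on }\Xi_1,\qquad\kappa=C(e^{9t}\delta_1^{-5}\delta_2)^6\ \text{ on }\Xi_2.
\]
All $k$ inequalities therefore hold with probability at most $\prod_i\kappa(z_i)$. Summing over the free sequences and the operators gives the bound $(2\sum_z\kappa(z))^k$. Finally,
\[
2\sum_z\kappa(z)\le C\big(e^{27t}\delta_1+e^{54t}\delta_1^{-30}\delta_2^2\big)=C\big(e^{-3t}+e^{-46t}\big)\le e^{-t}.\qedhere
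\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:prob}}

Suppose that the event in the statement occurs, and write $R=\lambda P$. Since $P$ is monic, $|\lambda|\le e^{t_0}$. For $j\ge0$ put $t_j=2^jt_0$, and let $S_j$ be the set of critical points with
\[
e^{-2000t_j}\le|J|<e^{-1000t_j}.
\]
These sets partition the $T$-degenerate points. Since $\sum_j2^{-j/2}<4$, there is $j$ such that
\[
\#S_j\ge\tfrac14c_1d^2\,2^{-j/2}.
\]
Write $S=S_j$, $t=t_j$ and $n=\#S$. Then $n\le d^2$ and $nt\ge c_1d^3/4\ge d^{5/2}$.

The polynomials required in Lemma \ref{lem:select} are given by the classical Bezoutian. Let $p=(x_p,y_p)\in S$, and put $f_1=P$, $f_2=P_y$. Taking divided differences of monomials, we can write
\[
f_i=(x-x_p)B_{i1}+(y-y_p)B_{i2},\qquad\deg B_{il}<d,\qquad\|B_{il}\|_1\le d\,\|f_i\|_1.
\]
The determinant of the matrix $B=(B_{il})$ equals $J(p)$ at $p$. It vanishes at every other critical point $q$, because $B(q)$ annihilates the nonzero vector $q-p$. Hence $L_p=\det B/J(p)$ has the required values, and
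\[
\|L_p\|\le8d^3e^{2000t}\le e^{2001t}.
\]
So Lemma \ref{lem:select} applies with $m=2003$, where $p^*$ is a net point within distance $\delta(p^*)$ of $p$.

Every such $p^*$ is occupied. Indeed, $R(p)=R_y(p)=0$, and one of $|P_x(p)|$, $|P_{yy}(p)|$ is less than $e^{-500t}$. The derivatives of $R$ of order at most three are bounded by $d^3e^t$ on $\B$. For the appropriate operator $\partial$ we get
\[
|\Lambda_{p^*,\partial}(R)|\le e^t\big(e^{-500t}+2d^3\delta(p^*)\big)\le e^{2t}\delta(p^*).
\]

We conclude that, for some $j$, there is a $t_j$-free sequence of $k_j=\lceil cd^22^{-j/2}\rceil$ occupied points of the nets attached to $t_j$. By Lemma \ref{lem:gauss}, the probability of this is at most
\[
\sum_{j\ge0}e^{-k_jt_j}\le\sum_{j\ge0}\exp\big(-cd^2t_0\,2^{j/2}\big)\le e^{-c'd^2T}.
\]
This proves Proposition \ref{prop:prob}, and completes the proof of Theorem \ref{th:main}. \qed

\section{Stability and height of maximal curves}\label{sec:cor}

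\begin{proof}[Proof of Corollary \ref{cor:det}]
(i) Normalize $\|F\|=1$, and suppose that all real nonsingular forms within distance $\eta\le1$ of $F$ are maximal. For independent standard Gaussian coefficients, this ball has probability at least $(\eta/(Cd))^{N_d}$. By Theorem \ref{th:main}, $\eta\le Cd\exp(-cd^4/N_d)$, which is less than $e^{-c'd^2}$.

(ii) Take $A$ from Lemma \ref{lem:coord}. Let $R=F\circ A$ and $H=\|R\|_1$, and write $R(x,y,1)=\lambda P$ with $P$ admissible, so that $|\lambda|\le H$. The forms $R$ and $R_y$ have $d(d-1)$ simple common zeros, none on the line $z=0$. Poisson's formula for the resultant \cite[Chapter 3, Theorem 3.4]{CLO} gives
\[
\operatorname{Res}(R,R_y,R_xR_{yy})=\pm\operatorname{Res}\big(R|_{z=0},R_y|_{z=0}\big)^{2d-3}\prod_{a\text{ critical}}\lambda^2J(a).
\]
The left-hand side is an integer, and the right-hand side is nonzero. By Hadamard's inequality, the binary resultant has modulus at most $(dH)^{2d-1}$. We always have $|J(a)|\le4d^3$. By Proposition \ref{prop:geo}, $|J(a)|<e^{-c_1d^2}$ for at least $c_1d^2$ points. Therefore
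\[
1\le(dH)^{4d^2}\,(4d^3H^2)^{d^2}\,e^{-c_1^2d^4},
\]
so that $H\ge e^{cd^2}$. Since $H\le d^{Cd}\max|a_{ij}|$, statement (ii) follows.

For optimality, take all $\theta_\alpha=3/2$ in \eqref{eq:box} and multiply the form by $8d^2b^{d^2}$. We obtain an integer form of norm at most $e^{Cd^2}$. By Lemma \ref{lem:harnack}, every nonsingular form obtained from it by changing each coefficient by at most $4d^2$ is maximal. The discriminant is a nonzero polynomial of degree $3(d-1)^2$ in the coefficients, so it cannot vanish on the whole integer grid of changes bounded by $2d^2$. Any nonsingular form in this grid is a maximal integer form of norm at most $e^{Cd^2}$, and all nonsingular real forms within distance one of it are maximal.
\end{proof}

\begin{appendices}

\section{Choice of coordinates}\label{app:coord}

\begin{proof}[Proof of Lemma \ref{lem:coord}]
Let $f(u,v)=F(u,1,v)$, and consider the grid $\{1,\dots,d^4\}^2$. A polynomial $\phi$ in one variable of degree at most $d$ satisfies $|\phi'|\le2d|\phi|$ at all integers, with at most $d$ exceptions. This is trivial if $\phi\equiv0$; otherwise each exception is at distance less than $1/2$ from a root.

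Apply this to every partial derivative of $f$, including $f$ itself, along every horizontal and vertical line of the grid. We exclude in this way at most $2(d+1)^2d^5$ grid points. We also exclude the points $(a,b)$ such that $(a:1:b)$ lies on an inflectional tangent of the curve. There are at most $3d^2$ such tangents, and they exclude at most $3d^6$ points. For large $d$ some grid point $(a,b)$ remains, and it satisfies
\begin{equation}\label{eq:logder}
|\partial^\alpha f(a,b)|\le(2d)^{|\alpha|}|f(a,b)|\qquad\text{for all }\alpha.
\end{equation}
In particular $f(a,b)\ne0$. So $(a:1:b)$ is not on the curve, and the projection from this point has exactly $d(d-1)$ critical points, all of them simple.

The corresponding tangent lines have slopes $s_l\in\C\cup\{\infty\}$ in the $(u,v)$-plane. Choose an integer $0\le j\le d(d-1)$ with $|s_l-j|\ge1/2$ for all $l$, and define
\[
A(x,y,z)=\big(d^4ay+2x,\ d^4y,\ d^4by+2jx+z\big).
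\]
There are at most $d^{10}$ such matrices; they are invertible, and their entries are at most $d^8$. The point $(0:1:0)$ is mapped to $(a:1:b)$. The line joining $(a:1:b)$ to $A(x,y,z)$ has slope $j+z/(2x)$, so in the new coordinates all critical points satisfy $|x/z|\le1$.

Finally,
\[
(F\circ A)(x,1,z)=d^{4d}f\Big(a+\frac{2x}{d^4},\ b+\frac{2jx+z}{d^4}\Big).
\]
The constant term of this polynomial is the coefficient of $y^d$ in $F\circ A$. By Taylor's formula and \eqref{eq:logder}, the sum of the moduli of the other coefficients is at most the modulus of the constant term times
\[
\exp\big(2d(2j+3)/d^4\big)-1\le1.\qedhere
\]
\end{proof}

\section{The curve near a regular critical point}\label{app:local}

\begin{proof}[Proof of Lemma \ref{lem:local}]
On the bidisc of radius $1+1/d$, the derivatives of $P$ of order at most three are bounded by $6d^3$. Put $\lambda_1=P_x(a)$ and $\lambda_2=P_{yy}(a)/2$. Since $2|\lambda_1\lambda_2|\ge e^{-T}$ and $T\ge d$, we have $|\lambda_1|,|\lambda_2|\ge e^{-2T}$. Write $u=x-x_a$ and $v=y-y_a$. For $|u|\le4\rho=4e^{-9T}$ and $|v|\le e^{-3T}$, Taylor's formula gives
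\begin{align*}
P&=\lambda_1u+\lambda_2v^2+O\big(d^3(|u|^2+|uv|+|v|^3)\big)=(1+o(1))\lambda_1u+(1+o(1))\lambda_2v^2,\\
P_y&=(2+o(1))\lambda_2v+O(d^3|u|),
\end{align*}
where the $o(1)$ terms tend to zero uniformly as $d\to\infty$.

On the circle $|v|=e^{-3T}$ we have $|\lambda_2v^2|\ge e^{-8T}$, while $|\lambda_1u|\le24d^3e^{-9T}$. By Rouch\'e's theorem, for each $|u|<4\rho$ the polynomial $P$ has exactly two roots with $|v|<e^{-3T}$, and none on the circle. These roots form an open and closed subset $D_a'$ of $\pi^{-1}\{|u|<4\rho\}$.

On $D_a'$ we have $|\lambda_2v^2|\ge|\lambda_1u|/2$, and hence $|\lambda_2v|\ge\frac12e^{-T/2}|u|^{1/2}$. This dominates the error term $O(d^3|u|)$, so that
\[
|P_y|\ge|\lambda_2v|\ge e^{-T}|u|^{1/2}.
\]
Thus $D_a'$ is a double cover of the disc $|u|<4\rho$, branched only at $a$. It is therefore a disc with coordinate $w=\sqrt u$, and $D_a=\{|w|<\sqrt\rho\}$. This proves the first inequality of the lemma. The holomorphic function $y(w)-y(-w)$ vanishes at $0$ and is bounded by $2$, so the second inequality follows from the Schwarz lemma.

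If $D_b$ meets $D_a$, then $D_b$ is a connected subset of $\pi^{-1}\{|u|<4\rho\}$ which meets $D_a'$, so $D_b\subset D_a'$. Since $a$ is the only critical point in $D_a'$, we get $b=a$.
\end{proof}

\end{appendices}

\end{document}
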